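\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Singular optimal designs in degenerate media.\\
The $p$-Laplacian in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\J{\mathfrak{J}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\e{\varepsilon}
\def\one{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every sufficiently large $p$, the one-phase free
boundary problem ruled by the $p$-Laplacian has a singular minimizer
in $\R^6$. The regularity theory known for $p=2$, in which singularities
first appear in dimension seven, therefore does not extend to the
$p$-Laplacian. For every $p>1$ we also exhibit a homogeneous, real
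analytic, anisotropic medium with a singular minimizer in $\R^3$. Each
example is the unique solution of an optimal design problem with a
volume constraint.
\end{abstract}

\tableofcontents

\section{Introduction}

Once an optimization problem with a volume constraint is known to have
a solution, one wants to know what the solution looks like. The
existence theory delivers a configuration whose boundary is a
hypersurface in a measure theoretic sense, and leaves room for a
singular set. Whether that set is really present depends on the
dimension and, as we shall see, on the law that governs the medium.

In the language of heat conduction the question reads as follows. A
fixed amount of insulating material is arranged so as to minimize the
loss of heat: must the free surface of the insulator be smooth? The
basic model is
\begin{equation}\label{design}
 \textrm{Min}\ \Big\{\int_{B_1}\|\nabla v\|^p\,dX \ \Big|\
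 v=\varphi\ge0 \textrm{ on }\partial B_1,\quad
 |\{v>0\}|\le\iota\Big\},
\end{equation}
where $v$ is the temperature, $\iota$ is the amount of material, and
the exponent $p>1$ and the norm $\|\cdot\|$ describe the medium. The
Euclidean norm gives the $p$-Laplacian.

For the Dirichlet integral, problem (\ref{design}) was introduced by
Aguilera, Alt and Caffarelli, \cite{AAC}, who reduced it to the free
boundary theory of Alt and Caffarelli, \cite{AC}. The $p$-Laplacian was
treated by Oliveira and Teixeira, \cite{OT}, and by Fern\'andez Bonder,
Mart\'inez and Wolanski, \cite{FMW}, on the basis of the work of
Danielli and Petrosyan, \cite{DP}. In \cite{T}, which is our starting
point, Teixeira considers general $p$-degenerate media and nonlinear
fluxes, and sets the goal of smoothness up to a possible negligible
singular set.

For the Laplacian the size of that set is now understood. The
monotonicity formula of Weiss, \cite{W}, reduces the matter to
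homogeneous minimizers of the Alt--Caffarelli functional. These are
flat in dimension three, \cite{CJK}, in dimension four, \cite{JS}, and,
by the recent preprint \cite{OAI}, in dimensions five and six. De Silva
and Jerison, \cite{DJ}, found a singular one in $\R^7$; further examples
in dimensions $n\ge7$ are in \cite{FTW}. Thus the singular set has
dimension at most $n-7$.

Much less is known in nonlinear media. Karakhanyan, \cite{K}, studied
stable cones in $\R^3$ and showed that they are flat for the
$p$-Laplacian when $2<p<5$. De Rosa, Neumayer and Yu, \cite{DNY}, have
just proved that the singular set has codimension strictly larger than
two, and is empty in the plane, both for the $p$-Laplacian and for
uniformly convex integrands. For the latter class they announce a
singular minimizer in $\R^3$, to appear in a forthcoming work. For the
$p$-Laplacian, to our knowledge, nothing has excluded that the bound
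$n-7$ holds for every $p$.

In this paper we show that it does not. \emph{For all large $p$, the
Alt--Caffarelli functional of the $p$-Laplacian has a minimizer in
$\R^6$ whose free boundary is a double cone} (Theorem \ref{main}).
Consequently the singular set can have dimension $n-6$ for every
$n\ge6$. The same cone is the unique optimal configuration of a problem
of the form (\ref{design}). We also prove that the corresponding cone in
dimensions $n\le5$ is not a minimizer for any $p$ (Proposition
\ref{five}).

The mechanism is particular to large exponents. The cone has aperture of
order $p^{-1/2}$, and its stability is decided in a thin layer around
its equator. After that layer is stretched, the $p$-Laplace equation
turns into a planar equation that can be solved explicitly. In the
limit, the stability condition is
\begin{equation}\label{criterion}
 \beta\tanh\beta\ge1,\qquad \beta=\frac{(n-2)\pi}{4\sqrt{n-1}},
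\end{equation}
which holds exactly when $n\ge6$. The main task is to obtain global
minimality, for finite $p$. Competitors below the cone are excluded by a
family of subsolutions, as in \cite{DJ}; ours come from a hodograph
transform. For competitors above the cone we use convex duality and
transport the heat flux, much as in McCann's displacement interpolation,
\cite{Mc}. The planar equation is known in other contexts: it is a
first order mean field game with logarithmic coupling, \cite{LL}, and
is related to the exponential functionals of Evans, \cite{E}.

Our second result concerns the wider class of media of \cite{T}.
\emph{For every $p>1$ there is an explicit, real analytic, uniformly
convex norm for which (\ref{design}) has a singular solution in $\R^3$}
(Theorem \ref{three}). The existence of some singular minimizer in
$\R^3$ is the announcement of \cite{DNY} mentioned above, whose
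construction we have not seen. What we add to that statement is that the
integrand can be homogeneous of any degree $p>1$, as \cite{T} requires,
and analytic. The proof is a calibration in the sense of \cite{ABD}.
Morgan's cone, \cite{Mo}, is the classical example of this kind for
surface energies.

Let us also say what is not proved. Our threshold for $p$ is not
explicit, and we do not decide whether all minimizers for the
$p$-Laplacian are regular in dimensions three to five. Our boundary data
vanish on part of the sphere, as allowed in \cite{AAC}, whereas \cite{T}
prescribes a positive temperature.

Section \ref{setup} fixes the variational framework. In section
\ref{cone} we construct the cone and find its limit as $p\to\infty$.
Sections \ref{above} and \ref{below} deal with larger and smaller
configurations, respectively. The main theorem is obtained in section
\ref{six}. Section \ref{aniso}, on anisotropic media, depends only on
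section \ref{setup}.

\section{Mathematical set-up}\label{setup}

Let $1<p<\infty$ and $p'=p/(p-1)$. We consider norms $\|\cdot\|$ on
$\R^n$ whose square is smooth, with positive definite Hessian, away from
the origin. The map $\mathcal A(\xi)=D(\frac1p\|\xi\|^p)$ is then a
$p$-degenerate elliptic map in the sense of \cite{T}, independent of the
point. Until section \ref{aniso} the norm is the Euclidean one.

Given a Lipschitz function $U\ge0$, homogeneous of degree one, put
$$
 \K(U):=\{v\in W^{1,p}_{\rm loc}(\R^n)\ |\ v\ge0,\ v=U
 \textrm{ outside }B_1\}.
$$
The Alt--Caffarelli functional is
$$
 \J(v):=\int_{B_1}e(v)\,dX,\qquad
 e(v):=\frac1p\|\nabla v\|^p+\frac1{p'}\one_{\{v>0\}}.
$$
With these constants the free boundary condition is $\|\nabla v\|=1$.
If $U$ minimizes $\J$ in $\K(U)$, then by scaling it is a minimizer in
every ball. The link with the volume constraint is immediate.

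\begin{lemma}\label{volume}
If $U$ is the only minimizer of $\J$ in $\K(U)$, then it is the only
solution of (\ref{design}) with $\varphi=U$ and $\iota=|\{U>0\}\cap B_1|$.
\end{lemma}
\begin{proof}
Taking the positive part strictly improves a competitor that changes
sign. A competitor $v\ge0$ with $\int\|\nabla v\|^p\le\int\|\nabla U\|^p$
has $\J(v)\le\J(U)$.
\end{proof}

We need two more standard facts.

\begin{lemma}\label{largest}
The functional $\J$ has a largest minimizer in $\K(U)$. It is invariant
under every orthogonal map that preserves $U$ and the norm.
\end{lemma}
\begin{proof}
By the direct method the set of minimizers is nonempty and compact in
$L^p(B_1)$. It is closed under maxima, because
$e(v\vee w)+e(v\wedge w)=e(v)+e(w)$ a.e. Hence a minimizer with largest
integral is the largest one, and its uniqueness gives the invariance.
\end{proof}

\begin{lemma}\label{touch}
Let $p>n$ and let $v$ minimize $\J$ in $\K(U)$. Let $V$ be smooth near
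$X_0\in B_1$, with $\nabla V(X_0)\ne0$ and $\Delta_pV(X_0)>0$. Assume
that $V(X_0)>0$ or $|\nabla V(X_0)|>1$. Then $V$ cannot touch $v$ from
below at $X_0$.
\end{lemma}
\begin{proof}
Suppose it does. Since $p>n$, $v$ is continuous. Near $X_0$ let
$W=V-|X-X_0|^4+\delta$, $w=v\vee W$ and $S=|\nabla W|^{p-2}\nabla W$.
For small $\delta>0$ the set $\{w>v\}$ is a small neighborhood of $X_0$,
in which $\dv S>0$. There $e(v)-e(w)\ge S\cdot\nabla(v-w)$ a.e. This is
convexity where $v>0$, and follows from $|\nabla W|\ge1$ where $v=0$.
Thus $\J(v)-\J(w)\ge\int(w-v)\dv S>0$, a contradiction.
\end{proof}

\section{Basic analytic properties of the axially symmetric cone}
\label{cone}

In this section we construct our candidate and describe it for large
$p$. Write $X=(X',X_n)$ and
$$
 \e:=\frac1{p-1},\qquad m:=n-2\ge1,\qquad \rho:=|X'|,\qquad
 z:=\frac{X_n}{\sqrt\e},\qquad t:=\frac z\rho .
$$
The symbol $\nabla$ always refers to the variable $X$. Let $u(\rho,z)$
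have $u_\rho>0$, and put $A=-u_z/(\e u_\rho)$. Then
$|\nabla u|^2=u_\rho^2(1+\e A^2)$, and $\Delta_pu$ is a positive
multiple of
\begin{equation}\label{plap}
 (1+\e^2A^2)u_{\rho\rho}-2(1-\e)Au_{\rho z}+(1+A^2)u_{zz}
 +\e m(1+\e A^2)\frac{u_\rho}\rho .
\end{equation}

\subsection{Construction}

Let $A(t)$ and $\Pi(t)>0$ solve
\begin{equation}\label{ode}
 A'=\frac{m(1+\e A^2)(1-\e tA)}D,\qquad
 \frac{\Pi'}\Pi=\frac{\e m(1+\e A^2)t}D,\qquad A(0)=0,
\end{equation}
where $D:=(t+A)^2+(1-\e tA)^2$. The function $A$ is odd and increases
as long as $\e tA<1$. So there is a first $t_0>0$ with $\e t_0A_0=1$,
where $A_0:=A(t_0)$. Normalize $\Pi(t_0)=(1+\e A_0^2)^{-1/2}$ and define
\begin{equation}\label{defU}
 U:=\Pi(t)\,(\rho-\e A(t)z)\ \textrm{ in }\ \Omega:=\{|z|<t_0\rho\},
 \qquad U:=0\ \textrm{ elsewhere}.
\end{equation}
From (\ref{ode}) we find, in $\Omega$,
\begin{equation}\label{derU}
 U_\rho=\Pi,\quad U_z=-\e A\Pi,\quad
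 U_{zz}=-\frac{\e m(1+\e A^2)\Pi}{\rho D},\quad
 U_{\rho z}=-tU_{zz},\quad U_{\rho\rho}=t^2U_{zz}.
\end{equation}
Hence (\ref{plap}) vanishes, and $U$ is positive and $p$-harmonic in
$\Omega$. The function $q:=|\nabla U|$ depends only on $t$ and satisfies
\begin{equation}\label{q}
 \frac1\e(\log q)'=\frac{m(t+A)}D,\qquad q(\pm t_0)=1 .
\end{equation}
So $U$ solves the free boundary problem away from the vertex of the
double cone $\partial\Omega$. From now until Theorem \ref{main},
$n=6$ and $m=4$.

\subsection{The limit equation}

For large $p$ the relevant operator is
$$
 \M g:=g_{\rho\rho}+2g_zg_{\rho z}+(1+g_z^2)g_{zz}.
$$
It is linearized by a Legendre transform.

\begin{lemma}\label{legendre}
Let $\Psi(\tau,\omega)$ be smooth and put
\begin{equation}\label{hodo}
 \rho=\Psi_\tau,\qquad z=-\Psi_\omega-4\omega\Psi_\tau,\qquad
 H=\begin{pmatrix}\Psi_{\tau\tau}&\Psi_{\tau\omega}\\
 \Psi_{\tau\omega}&\Psi_{\omega\omega}+4\Psi_\tau\end{pmatrix}.
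\end{equation}
The map $(\tau,\omega)\mapsto(\rho,z)$ has Jacobian $-\det H$. Where it
is a diffeomorphism, the function
$g(\rho,z):=\rho(4\tau-8\omega^2)-4\omega z-4\Psi$ satisfies
$$
 g_z=-4\omega,\qquad g_\rho+\tfrac12g_z^2=4\tau,\qquad
 \M g=4\,\frac{\tr H}{\det H}.
$$
\end{lemma}
\begin{proof}
By (\ref{hodo}), the expression defining $g$ is stationary in
$(\tau,\omega)$. This gives the first derivatives. The matrix $H$ sends
$(d\tau,d\omega)$ to $(d\rho,-dz-4\omega\,d\rho)$, and these two forms
are dual to the fields $\partial_\rho+g_z\partial_z$ and $-\partial_z$.
Therefore $\M g=4(\partial_\rho+g_z\partial_z)\tau-4\partial_z\omega
=4\tr H^{-1}$.
\end{proof}

We shall use the notation
$$
 x:=\sqrt5\,\omega,\qquad \omega_0:=\frac\pi{2\sqrt5}=0.702\ldots,
 \qquad a_\infty:=4\omega_0,\qquad
 \bar\Psi:=\frac{e^\tau\cos x}{\sqrt5}.
$$
For $\Psi=\bar\Psi$ we have $\tr H=0$ and
$\det H=-e^{2\tau}(\sin^2x+\frac15\cos^2x)$. Since
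$t=\sqrt5\tan x-4\omega$ increases with $\omega$, (\ref{hodo}) maps the
strip $|\omega|\le\omega_0$ diffeomorphically onto
$\{\rho\ge0\}\setminus\{0\}$. Call $(\bar\tau,\bar\omega)$ the inverse
map and $\bar g$ the resulting solution of $\M\bar g=0$. The functions
$a:=-\bar g_z=4\bar\omega$ and $b:=t+a$ depend only on $t$, and
\begin{equation}\label{limit}
 b=\sqrt5\tan(\sqrt5\,\bar\omega),\qquad a'=\frac4{1+b^2},\qquad
 e^{\bar\tau}=\rho\sqrt{5+b^2},\qquad
 \bar g=\rho\bar g_\rho+z\bar g_z-4\rho .
\end{equation}
On $\{\rho=0\}$ we have $e^{\bar\tau}=|z|$ and $\bar g=-a_\infty|z|$.
The function $\bar g$ is continuous at the origin, and its second
derivatives are homogeneous of degree $-1$.

Below, $o(\cdot)$ refers to $\e\to0$ and is uniform in all other
variables. The constants $c,C>0$ do not depend on $\e$.

\begin{lemma}\label{conv}
We have $A_0\to a_\infty$ and, in $\overline\Omega\setminus\{0\}$,
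$$
 A=a+o(1),\quad U_\rho=1+o(1),\quad
 U_{\rho z}=\e(1+o(1))\bar g_{\rho z},\quad
 U_{zz}=\e(1+o(1))\bar g_{zz},
$$
\begin{equation}\label{logU}
 \frac1\e\log U_\rho=4\log\frac{\e a_\infty}\rho+\bar g_\rho+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Take $t\ge0$. On bounded intervals $A\to a$, by (\ref{ode}) and
(\ref{limit}). Since $0\le A'/(1+\e A^2)\le4t^{-2}$, the convergence is
uniform on $[0,t_0]$ and $A_0\to a_\infty$. It follows that
$D=(1+o(1))(1+b^2)$ and
$$
 \frac{t+A}D-\frac b{1+b^2}=\frac{o(1)}{(1+t)^2}.
$$
Here $b/(1+b^2)$ is the derivative of $\log\sqrt{5+b^2}$. We integrate
(\ref{q}) from $t_0$, where $\e a_\infty\sqrt{5+b^2}=1+o(1)$, and get
$\e^{-1}\log q=4\log(\e a_\infty e^{\bar\tau}/\rho)+o(1)$. This is
$O(|\log\e|)$, so $q\to1$. Now $U_\rho=q(1+\e A^2)^{-1/2}$ gives
(\ref{logU}), and (\ref{derU}) gives the rest.
\end{proof}

\section{Larger configurations and the transport of the flux}
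\label{above}

Here we compare $U$ with symmetric competitors $v\ge U$. The strategy is
the following. Such a competitor pays for the part of the cone it
invades, and in return it changes the heat flux across $\partial\Omega$.
We reroute the stream lines of $U$ so that they carry the new flux, and
show that the rerouting is worth less than the price paid.

We use coordinates adapted to the upper half of $\partial\Omega$. Let
$\kappa:=\e A_0$, $\tan\alpha:=\sqrt\e A_0$ and
$$
 \eta:=(\rho-\kappa z)\cos\alpha,\qquad s:=(z+A_0\rho)\cos\alpha,\qquad
 \varrho:=\eta+\kappa s=\frac\rho{\cos\alpha}.
$$
Then $(\eta,\sqrt\e s)$ are orthonormal coordinates of the meridian
plane, with unit vectors $e_\eta,e_s$. In $\{z>0\}$ the set $\Omega$ is
$\{\eta>0\}$ and its complement is $\{-\kappa s\le\eta\le0\}$. In this
section all functions depend only on $(\rho,|z|)$. We drop a constant
factor and integrate over $\{z>0\}$ against $\varrho^4\,d\eta\,ds$.

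The stream lines of $U$ solve $dz/d\rho=-A$, that is,
$$
 \frac{ds}{d\eta}=\frac{A_0-A}{1+\e A_0A}=:\mathfrak v(\eta/s)\ge0 .
$$
They foliate $\Omega\cap\{z>0\}$. By homogeneity, the one issuing from
$(\eta,s)=(0,\zeta)$ is $s=\zeta\,\mathfrak s(r)$, where $r=\eta/\zeta$.
Their spacing is $\partial s/\partial\zeta=j(r):=\mathfrak s-r\mathfrak s'$.
The first lemma selects the profile along which we shall displace them.

\begin{lemma}\label{profile}
There is a Lipschitz, nonincreasing, compactly supported function
$\chi\colon[0,\infty)\to[0,1]$, with $\chi(0)=1$, such that for all
large $p$ the quantities
$$
 c_1:=\frac\chi j,\qquad c_2:=-\frac{r\chi'}j,\qquad
 E:=8\kappa+\int_0^\infty\chi'^2dr
$$
satisfy
\begin{equation}\label{cs}
 0\le c_1\le1,\qquad c_2\ge0,\qquad \int c_1\,dr\le\frac12,\qquad
 E+\int(2c_1-c_2)^2dr\le\frac83 .
\end{equation}
\end{lemma}
\begin{proof}
We have $t+A_0=(1+\kappa A_0)/(\kappa+\eta/s)$ and
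$0\le A'\le C(1+t)^{-2}$. So the functions $\mathfrak v$ are uniformly
Lipschitz. They converge uniformly, and in $C^1$ away from $\eta/s=0$.
Since $j'=-r\mathfrak v'j/\mathfrak s^2$ and $j(0)=1$, the function $j$
is positive. It converges in $C^1_{\rm loc}([0,\infty))$ to the spacing
$\bar\jmath$ of the flow $dz/d\rho=-a$, and $\bar\jmath\,'(0)=0$.

Parametrize the limit stream line $\zeta=1$ by
$\omega=\bar\omega\in(0,\omega_0]$. Along it $r=\rho$,
$\bar\jmath=z+a\rho=br$ and $dr/r=-dt/b$. From (\ref{limit}),
$$
 \bar\jmath=(\sin x)^{4/5},\qquad
 dr=-\bar\jmath\,(1+b^{-2})\,d\omega,\qquad b=\sqrt5\tan x .
$$
Take $\chi=\bar\jmath^{\,1/2}h(\omega)$. Then
$$
 \chi'=-\bar\jmath^{\,-1/2}\,\frac{h'+2h/b}{1+b^{-2}},\qquad
 \frac{2\chi+r\chi'}{\bar\jmath}
 =\bar\jmath^{\,-1/2}\,\frac{2h-h'/b}{1+b^{-2}},
$$
and so
\begin{equation}\label{hform}
 \int_0^\infty\Big(\chi'^2+\frac{(2\chi+r\chi')^2}{\bar\jmath^{\,2}}\Big)dr
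 =\int_0^{\omega_0}(h'^2+4h^2)\,d\omega .
\end{equation}
For $h=\omega/\omega_0$ this is $\omega_0^{-1}+\frac43\omega_0<2.4$. We
fix $h=(\omega-\omega_1)^+/(\omega_0-\omega_1)$, with $\omega_1>0$ so
small that (\ref{hform}) is below $5/2$. Then $\chi$ is nonincreasing
in $r$ and has compact support.

Since $h\le2x/\pi\le\sin x$, we have $\chi<\bar\jmath$ for $r>0$. Also
$\chi'(0)<0$. The $C^1$ convergence therefore gives $\chi\le j$ for
large $p$. Finally, using $x\cot x\le1$,
$$
 \int\frac\chi{\bar\jmath}\,dr
 =\int_0^{\omega_0}h\,(\sin x)^{2/5}\Big(1+\frac{\cot^2x}5\Big)d\omega
 \le\omega_0\Big(\frac12+\frac2{\pi^2}\Big)<0.495 .
$$
The two integral bounds in (\ref{cs}) follow for large $p$.
\end{proof}

The next lemma is the nonlinear core of the argument. For $\delta\ge0$
define $\Lambda_\delta$ on $(-1,\infty)$ by
$\Lambda_\delta''(\xi)=(1+\xi)^{-2-\delta}$ and
$\Lambda_\delta(0)=\Lambda_\delta'(0)=0$.

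\begin{lemma}\label{pointwise}
Assume (\ref{cs}) and $0\le\delta\le\frac14$. There is a constant
$\beta$ such that, for all $\xi>-1$ and $\theta\ge0$,
\begin{equation}\label{pw}
 \frac E2\theta^2+\int\Lambda_\delta(c_1\xi+c_2\theta)\,dr
 \le\frac23\Lambda_{1/4}(\xi)+\beta\,\theta(\xi+2\theta).
\end{equation}
\end{lemma}
\begin{proof}
Let $I_{ik}=\int c_ic_k\,dr$, so that $I_{11}\le\frac12$, and put
$\beta=2(\frac23-I_{11})+I_{12}\ge I_{12}$. Suppose first that both
functions $\Lambda$ are replaced by $w\mapsto w^2/2$. The right side of
(\ref{pw}) minus the left side is then
\begin{equation}\label{quad}
 \frac12\Big(\frac23-I_{11}\Big)(\xi+2\theta)^2
 +\frac12\Big(\frac83-E-\int(2c_1-c_2)^2dr\Big)\theta^2\ \ge\ 0 .
\end{equation}

Let $\xi\le0$. The remainder
$$
 \mathcal R_\delta(w):=\Lambda_\delta(w)-\frac{w^2}2
 =w^2\int_0^1(1-u)\big[(1+uw)^{-2-\delta}-1\big]du
$$
is nonincreasing on $(-1,\infty)$. This fact and the integral formula give
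$$
 \mathcal R_\delta(c_1\xi+c_2\theta)\le\mathcal R_\delta(c_1\xi)
 \le c_1^2\,\mathcal R_{1/4}(\xi).
$$
As $\mathcal R_{1/4}(\xi)\ge0$ and $I_{11}\le\frac23$, (\ref{pw})
follows from (\ref{quad}).

Let $\xi\ge0$. On $[0,\infty)$ we have $\Lambda_\delta''\le1$ and
$\Lambda_\delta'\le\frac54\Lambda_{1/4}'$. With the convexity of
$\Lambda_\delta$, this yields
$$
 \Lambda_\delta(c_1\xi+c_2\theta)\le\tfrac54c_1\Lambda_{1/4}(\xi)
 +c_1c_2\xi\theta+\tfrac12c_2^2\theta^2 .
$$
Integrate in $r$. Now use $\frac54\cdot\frac12<\frac23$, $I_{12}\le\beta$
and $\frac12(E+I_{22})\le2\beta$; the last of these is (\ref{quad}) at
$\xi=0$.
\end{proof}

\begin{proposition}\label{upper}
Let $p$ be large. If $v\in\K(U)$ depends only on $(\rho,|z|)$, $v\ge U$
and $v\ne U$, then $\J(v)>\J(U)$.
\end{proposition}
\begin{proof}
\emph{Step 1. The energy outside $\Omega$.} Since $p>6$, $v$ is
continuous. Fix $s$, and let $\varrho_0$ be the largest
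$\varrho\in[0,\kappa s]$ at which $v$ vanishes, with $\varrho_0=0$ if
there is none. For $\varrho>\varrho_0$, Young's inequality with
$\sigma=(\varrho_0/\varrho)^4\le1$ gives
$e(v)\ge\sigma v_\eta+\frac1{p'}(1-\sigma)$. Put
$$
 \mu_0(s):=\Big(\frac{\varrho_0}{\kappa s}\Big)^4,\qquad
 \mathcal B(\mu):=\frac15-\mu+\frac45\mu^{5/4}.
$$
Note that $\mathcal B$ has a double zero at $1$ and is positive
elsewhere, and that $\mu_0=1$ for large $s$. Integrating, we get
\begin{equation}\label{outside}
 \int_{\Omega^c}e(v)\ge\kappa^4\int s^4\mu_0\,v|_{\eta=0}\,ds
 +\frac{\kappa^5}{p'}\int s^5\mathcal B(\mu_0)\,ds .
\end{equation}

\emph{Step 2. The rerouted flux.} For large $L$ let
$\mu=\max\{\mu_0,1/L\}+\lambda_L\one_{[L,2L]}$, where
$0\le\lambda_L=O(L^{-5})$ is chosen so that $\int s^4(\mu-1)ds=0$. As
$L\to\infty$, the two integrals on the right of (\ref{outside}),
computed for $\mu$, converge to those for $\mu_0$. Define $Y(\zeta)$ by
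$$
 \int_0^Ys^4\mu\,ds=\frac{\zeta^5}5,\qquad\textrm{and put}\qquad
 y:=Y-\zeta,\quad \theta:=\frac y\zeta .
$$
The map $Y$ is bi-Lipschitz, and $y$ is nonnegative and vanishes for
large $\zeta$. Substituting $s=Y(\zeta)$ and integrating by parts,
\begin{equation}\label{lagr}
 \int s^5\mathcal B(\mu)\,ds
 =\int\Big(\frac{Y^5Y'}5-\zeta^4Y+\frac45\zeta^5Y'^{-1/4}\Big)d\zeta
 =\frac14\int\zeta^5\Lambda_{1/4}(y')\,d\zeta .
\end{equation}

Replace the stream lines by the curves
$s=f(\eta,\zeta):=\zeta\,\mathfrak s(r)+y(\zeta)\chi(r)$. We have
$f_\zeta=jQ$, with
$$
 Q:=1+c_1y'+c_2\theta\ge\min\{1,Y'\}.
$$
So these curves again foliate $\Omega\cap\{z>0\}$. The field
$$
 S:=\Big(\frac{\kappa\zeta}\varrho\Big)^4\,
 \frac{e_\eta+\sqrt\e f_\eta e_s}{f_\zeta}
$$
is bounded and divergence free, with stream function $\kappa^4\zeta^5/5$.
On $\{\eta=0\}$ it satisfies $S\cdot e_\eta=\mu$. For $y=0$ it is
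$\bar S:=q^{p-2}\nabla U$, since the two fields are then parallel,
divergence free and equal on $\{\eta=0\}$. In general $S=\bar S$ outside
a bounded set and in a conical neighborhood of $\{z=0\}$. As $U=0$ on
$\partial\Omega$, we have $\int_\Omega(S-\bar S)\cdot\nabla U=0$.
Because $v>0$ in $\Omega$, Young's inequality now gives
\begin{equation}\label{inside}
 \int_\Omega\big(e(v)-e(U)\big)\ge-\kappa^4\int s^4\mu\,v|_{\eta=0}\,ds
 -\frac{\mathcal D}{p'},\qquad
 \mathcal D:=\int_\Omega\big(|S|^{p'}-|\bar S|^{p'}\big).
\end{equation}

\emph{Step 3. The cost of the rerouting.} Recall that $p'=1+\e$. In the
variables $(r,\zeta)$,
$$
 \mathcal D=\kappa^4\iint\zeta^5w(r)
 \big(P^{p'/2}Q^{-\e}T^{-4\e}-1\big)\,dr\,d\zeta,
$$
where $w=q\sqrt{1+\e\mathfrak s'^2}=1+o(1)$ and
$$
 P:=\frac{1+\e(\mathfrak s'+\theta\chi')^2}{1+\e\mathfrak s'^2},\qquad
 T:=1+c_3\theta,\qquad c_3:=\frac{\kappa\chi}{r+\kappa\mathfrak s}.
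$$
The part of the integrand that is linear in $(y',\theta)$ has integral
zero. Indeed, replace $y$ by $\lambda y$ with $|\lambda|$ small.
Inequality (\ref{inside}) for $v=U$ shows that the resulting
$\mathcal D(\lambda)$ is nonnegative, so $\mathcal D'(0)=0$.

For small $\e$, the weighted inequality between the arithmetic and
geometric means gives
$$
 P^{p'/2}Q^{-\e}T^{-4\e}-1\le\frac{p'}2(P-1)+\frac13(Q^{-3\e}-1)
 +4\e(T^{-1}-1).
$$
Both sides have the same linear part. Once it is removed, the right side
is at most
$$
 \e\Big[\frac{p'}2\chi'^2\theta^2+(1+3\e)\Lambda_{3\e}(Q-1)
 +4c_3^2\theta^2\Big].
$$
We have $\int c_3^2\,dr\le\kappa$. Moreover
$\zeta^5\theta(y'+2\theta)=\frac12(\zeta^4y^2)'$ has integral zero. Hence
Lemma \ref{pointwise} and (\ref{lagr}) yield
$$
 \mathcal D\le(1+o(1))\,\kappa^4\e\,\frac23\int\zeta^5\Lambda_{1/4}(y')\,d\zeta
 =\Big(\frac2{3\omega_0}+o(1)\Big)\kappa^5\int s^5\mathcal B(\mu)\,ds,
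$$
with $o(1)$ independent of $v$ and $L$. We used
$\kappa/\e=A_0\to4\omega_0$.

\emph{Step 4. Conclusion.} Since $\omega_0>\frac23$, adding
(\ref{outside}) to (\ref{inside}) and letting $L\to\infty$ gives
$$
 \J(v)-\J(U)\ge c\,\kappa^5\int s^5\mathcal B(\mu_0)\,ds .
$$
If $\J(v)\le\J(U)$, then $\mu_0=1$ a.e., so $v=0$ on $\partial\Omega$.
As $U$ is $p$-harmonic in $\Omega$, strict convexity forces $v=U$ in
$\Omega$ and $v=0$ outside.
\end{proof}

\section{Smaller configurations and a hodograph barrier}\label{below}

We now construct a strict subsolution that lies below $U$ and is
asymptotic to it. We do so first for the limit equation, and then
transplant the result to finite $p$. Throughout,
$R:=(1+\rho^2+z^2)^{1/2}$.

\begin{lemma}\label{limitbarrier}
There is a smooth function $g$ on $\{\rho\ge0\}$ such that, with
$\phi:=g-\bar g$,
\begin{enumerate}
\item[(i)] $\phi\le-cR^{-2}$, and $|D^i\phi|\le CR^{-2-i}$ for $R\ge2$
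and $i=0,1,2$;
\item[(ii)] $\M g\ge cR^{-4}$;
\item[(iii)] $\Theta:=g_\rho+\frac12g_z^2-4\log(-g/a_\infty)\ge cR^{-3}$
on $\{\rho=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K(\omega)=\cosh\gamma\omega$, with $\gamma<2$ close to $2$. For
$0<\lambda\le1$ we apply Lemma \ref{legendre} to
$$
 \Psi^\lambda:=\bar\Psi+\frac\lambda2e^{-2\tau}K(\omega),\qquad
 |\omega|<\omega_0 .
$$
Here $H_{11}>0$ and $\tr H=\frac\lambda2(\gamma^2-4)e^{-2\tau}K<0$, so
$\det H<0$. For fixed $\omega$,
$$
 \rho=\frac{e^\tau\cos x}{\sqrt5}-\lambda e^{-2\tau}K
$$
increases with $\tau$ from $-\infty$ to $\infty$. For fixed $\rho\ge0$
we have $dz/d\omega=-\det H/H_{11}>0$; moreover $\tau\to\infty$ and
$z\to\pm\infty$ as $\omega\to\pm\omega_0$. So (\ref{hodo}) is a
diffeomorphism of $\{\Psi^\lambda_\tau\ge0\}$ onto $\{\rho\ge0\}$. Let
$(\tau_\lambda,\omega_\lambda)$ be its inverse, $g^\lambda$ the
associated function, and $g:=g^1$.

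By stationarity,
$\partial_\lambda g^\lambda=-2e^{-2\tau_\lambda}K(\omega_\lambda)$.
Therefore
\begin{equation}\label{phi}
 \phi=-2\int_0^1e^{-2\tau_\lambda}K(\omega_\lambda)\,d\lambda
 \qquad(\rho>0),
\end{equation}
and $\phi\le g^1-g^{1/2}<0$ on the closed half plane. On
$\{\Psi^\lambda_\tau\ge0\}$ we have $\lambda e^{-3\tau}\le1$, so
$|(\rho,z)|\le Ce^\tau$. Thus $\tau$ is large when $R$ is large. In that
range the map (\ref{hodo}) differs from the one of $\bar\Psi$ by a
relative error $O(e^{-3\tau})$, together with its derivatives. Hence,
uniformly in $\lambda$, $e^{\tau_\lambda}$ is comparable to $R$,
$-\det H$ is comparable to $R^2$, and the derivatives of order $i=1,2$
of $(\tau_\lambda,\omega_\lambda)$ are $O(R^{-i})$. With (\ref{phi}) and
Lemma \ref{legendre}, this proves (i) and (ii).

For (iii) we may take $\omega\ge0$. On $\{\rho=0\}$ we have
$\cos x=\sqrt5e^{-3\tau}K\ge cR^{-3}$ and $-g=4(\Psi-\omega\Psi_\omega)$.
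These give
\begin{align*}
 e^{-\Theta/4}=\frac{-g}{a_\infty e^\tau}
 &=\frac2\pi\Big[x\sin x+\frac{3-\gamma\omega\tanh\gamma\omega}2\cos x\Big]\\
 &=1-\frac2\pi\Big[I(x)-\frac{1-\gamma\omega\tanh\gamma\omega}2\Big]\cos x,
\end{align*}
where $I(x):=(\cos x)^{-1}\int_x^{\pi/2}u\cos u\,du$ is continuous on
$[0,\pi/2]$. It suffices to show that the last bracket is positive on
$[0,\pi/2]$. By continuity we need only check this for $\gamma=2$.

From $u\ge\sin u$ we get $I\ge\frac12\cos x\ge\frac12(1-\frac{x^2}2)$,
and at each point one of these inequalities is strict. Next,
$e^{4\omega_0}>16$ gives $\tanh2\omega_0>\frac{15}{17}>\frac54\omega_0$.
By concavity, $2\omega\tanh2\omega\ge\frac52\omega^2=\frac{x^2}2$. So the
bracket is positive.
\end{proof}

\begin{proposition}\label{barrier}
For all large $p$ there are a closed set
$\mathcal O=\overline\Omega\cap\{\rho\ge\e\rho_*\}$, with $\rho_*>0$, and
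a smooth function $V$ on $\mathcal O$ such that
\begin{enumerate}
\item[(a)] $U-V$ is positive and bounded, and $V<0$ on $\partial\mathcal O$;
\item[(b)] $V_\rho>0$ and $\Delta_pV>0$;
\item[(c)] $|\nabla V|>1$ on $\{V=0\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\rho_*\in(0,1)$ smaller than $\min_z(-g(0,z))$, a positive number.
In $\mathcal O$ we have $c\e\le\rho/R\le1$. Near the origin we shall
perturb the $p$-harmonic function
$$
 U_0:=\frac\rho{1-4\e}\Big(\frac{\e a_\infty}\rho\Big)^{4\e},\qquad
 U_0'=\Big(\frac{\e a_\infty}\rho\Big)^{4\e},
$$
and far from the origin we shall perturb $U$ itself. Write $U=U_0+\e G$.
In $\mathcal O\cap\{R\le3\}$ we have $U_0'=1+O(\e|\log\e|)$ and
$\bar g_\rho=O(|\log\e|)$, so Lemma \ref{conv} gives $DG=D\bar g+o(1)$.
By homogeneity $G=\rho G_\rho+zG_z-4U_0$. Comparing with (\ref{limit}),
we see that $G=\bar g+o(1)$ there as well.

Let $\vartheta(R)$ be a smooth function, equal to $0$ for $R\le2$ and to
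$1$ for $R\ge3$. Define
$$
 V:=U_0+\e\big(g+\vartheta(G-\bar g)+\Xi\big),\qquad
 \Xi:=L\e R^{-3}\rho\log\frac\rho R .
$$
The constant $L$ will be fixed before $\e$. The implied constants in
$O(\cdot)$ below do not depend on $L$ once $\e$ is small. Since
$\e\log\e\to0$, the corrector satisfies
\begin{equation}\label{corr}
 \Xi=o(R^{-2}),\quad D\Xi=o(R^{-3}),\quad
 \Xi_{\rho z},\,\Xi_{zz}=o(R^{-4}),\quad
 \Xi_{\rho\rho}=\frac{L\e}{\rho R^3}+o(R^{-4}).
\end{equation}

\emph{Proof of (a).} By Lemma \ref{limitbarrier}(i),
$V-U=\e\phi\,(1+o(1))$. This is negative and bounded, so $V<0$ on
$\mathcal O\cap\partial\Omega$. On the rest of $\partial\mathcal O$ we
have $\rho=\e\rho_*$ and $|z|<1$, and there
$V=\e(\rho_*+g(0,z)+o(1))<0$.

\emph{Proof of (b).} Clearly $V_\rho=1+o(1)$. Dividing (\ref{plap}) by
$\e(1+\e^2A^2)$, we obtain the operator
$$
 \N u=\frac1\e\Big(u_{\rho\rho}+4\e\frac{u_\rho}\rho
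 +\alpha_1(A)u_{\rho z}+\alpha_2(A)u_{zz}\Big)
 +\e\,\alpha_3(A)\frac{u_\rho}\rho ,
$$
where $\alpha_1\to-2A$, $\alpha_2\to1+A^2$ and $\alpha_3\to4A^2$ in
$C^1_{\rm loc}$. We claim that
\begin{equation}\label{NV}
 \N V=\M g+o(R^{-4})+\big(L+O(1)\big)\frac\e{\rho R^3}.
\end{equation}
Given the claim, we fix $L$ large, and (b) follows from Lemma
\ref{limitbarrier}(ii).

Let $R\le3$. Since $U_0''+4\e U_0'/\rho=0$, for any $F$ with $DF$,
$F_{\rho z}$ and $F_{zz}$ bounded we have
$$
 \N(U_0+\e F)=\M F+o(1)+O(\e/\rho).
$$
Apply this first to $F=G$ in $2\le R\le3$, where $\N U=0=\M\bar g$. With
Lemma \ref{conv} it gives
$(G-\bar g)_{\rho\rho}=o(1)+O(\e/\rho)$, while the other derivatives of
$G-\bar g$ of order at most two are $o(1)$. Applying it next to $V$ and
using (\ref{corr}), we get (\ref{NV}).

Let $R\ge3$, so that $V=U+\e\Phi$ with $\Phi=\phi+\Xi$. The slope $A_V$
of $V$ and the slope $A$ of $U$ are related by
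$$
 A_V-A=-\frac{\Phi_z+\e A\Phi_\rho}{U_\rho+\e\Phi_\rho}
 =-\phi_z+o(R^{-3}).
$$
Subtracting $\N U=0$, we find
\begin{align*}
 \N V={}&\Phi_{\rho\rho}+\alpha_1(A_V)\Phi_{\rho z}+\alpha_2(A_V)\Phi_{zz}\\
 &+\big[\alpha_1(A_V)-\alpha_1(A)\big]\frac{U_{\rho z}}\e
 +\big[\alpha_2(A_V)-\alpha_2(A)\big]\frac{U_{zz}}\e
 +O\Big(\frac\e{\rho R^3}\Big).
\end{align*}
By Lemmas \ref{conv} and \ref{limitbarrier}(i), the first five terms add
up to $\M g-\M\bar g+\Xi_{\rho\rho}+o(R^{-4})$. This is (\ref{NV}).

\emph{Proof of (c).} By Lemma \ref{limitbarrier}(iii), it suffices to
show that
\begin{equation}\label{fb}
 \frac1\e\log|\nabla V|=\Theta(0,z)+o(R^{-3})\qquad\textrm{on }\{V=0\}.
\end{equation}
If $R\le3$, then $V=0$ means $\rho=-\e g(0,z)(1+o(1))$. Moreover
$$
 \frac1\e\log|\nabla V|=4\log\frac{\e a_\infty}\rho
 +g_\rho+\frac12g_z^2+o(1),
$$
and (\ref{fb}) follows.

If $R\ge3$, put $\bar\rho=|z|/t_0=\e a_\infty|z|(1+o(1))$. From
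$U=-\e\Phi$ and $U_\rho=1+o(1)$ we get
$\rho-\bar\rho=-\e\phi\,(1+o(1))$. In particular $|z|$ is comparable to
$R$, $\rho\le C\e R$ and $|t|\ge c/\e$. Then (\ref{q}) gives
$$
 \frac1\e\log q=-(4+o(1))\log\frac\rho{\bar\rho}
 =-4\log\Big(1-\frac\phi{a_\infty|z|}\Big)+o(R^{-3}).
$$
From $|\nabla V|^2=(U_\rho+\e\Phi_\rho)^2+\e(AU_\rho-\Phi_z)^2$ we get
$$
 \frac1\e\log\frac{|\nabla V|}q
 =\phi_\rho+\bar g_z\phi_z+\frac12\phi_z^2+o(R^{-3}).
$$
Both right sides may be evaluated at $(0,z)$, with an error
$O(\e R^{-3})$. At that point $\bar g=-a_\infty|z|$ and
$\bar g_\rho+\frac12\bar g_z^2=4\log|z|$. Adding the two formulas
therefore gives (\ref{fb}).
\end{proof}

\section{Existence of a singular optimal configuration in dimension six}
\label{six}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
There is $p_0$ such that, for every $p\ge p_0$, the function $U$ defined
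by (\ref{defU}) in $\R^6$ is the only minimizer in $\K(U)$ of
$$
 \int_{B_1}\Big(\frac1p|\nabla v|^p+\frac1{p'}\one_{\{v>0\}}\Big)dX .
$$
It is also the only solution of problem (\ref{design}) for the Euclidean
norm, with $\varphi=U$ and $\iota=|\Omega\cap B_1|$. Its free boundary
is the double cone
$$
 |X'|=\frac{2\pi+o(1)}{\sqrt{5p}}\,|X_6|,
$$
which is singular at the origin. For every $n\ge6$ there is a minimizer
in $\R^n$ whose singular set has dimension $n-6$.
\end{theorem}
\begin{proof}
Let $v$ be a minimizer; we first show that $v\ge U$. With $V$ as in
Proposition \ref{barrier}, put $V_\lambda(X)=\lambda V(X/\lambda)$. By
(a), the closed set $\{V_\lambda\ge0\}$ lies in the interior of
$\lambda\mathcal O$, and it misses $\overline B_1$ for large $\lambda$.
Also $V_\lambda<U$, and $V_\lambda\to U$ pointwise in $\Omega$ as
$\lambda\to0$.

Suppose $v<U$ somewhere. Consider the values $\lambda>0$ for which
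$V_\lambda\ge v$ at some point. Any such point lies in $B_1$. These
values form a nonempty, bounded, relatively closed subset of
$(0,\infty)$. For the largest of them, $V_\lambda$ touches $v$ from
below. In view of (b) and (c), this contradicts Lemma \ref{touch}.

So every minimizer lies above $U$. The largest minimizer is symmetric by
Lemma \ref{largest}, and it equals $U$ by Proposition \ref{upper}. Hence
$U$ is the only minimizer, and Lemma \ref{volume} applies. The free
boundary is $\{\rho=\sqrt\e A_0|X_6|\}$, and $A_0\to2\pi/\sqrt5$.
Finally, $U(X_1,\dots,X_6)$ is a minimizer in $\R^n$, by comparison on
each six-dimensional slice.
\end{proof}

Dimension six cannot be lowered by means of these cones, whatever the
exponent. We use the second variation inequality, due to \cite{CJK} for
$p=2$ and to \cite[Sections 4 and 5]{K} for nonlinear energies. If the
cone (\ref{defU}) is a minimizer, then for all
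$\psi\in C^\infty_0(\R^n\setminus\{0\})$,
\begin{equation}\label{stab}
 \int_{\partial\Omega}\mathsf H\,\psi^2d\mathcal H^{n-1}\le
 \int_\Omega q^{p-2}\Big(|\nabla\psi|^2
 +(p-2)\frac{(\nabla U\cdot\nabla\psi)^2}{q^2}\Big)dX .
\end{equation}
Here $\mathsf H=m\rho^{-1}(1+\e A_0^2)^{-1/2}$ is the mean curvature of
the cone. The degeneracy of the operator plays no role, since $q$ is
bounded away from zero.

\begin{proposition}\label{five}
If $3\le n\le5$, the cone (\ref{defU}) is not a minimizer for any $p>1$.
\end{proposition}
\begin{proof}
In $\Omega\cap\{z>0\}$ use the coordinates $\xi:=A\Pi\in(0,\xi_0)$ and
$\tau$, where $e^{m\tau}:=\rho^mq^{p-2}\Pi$. By (\ref{ode}) and (\ref{q}),
$$
 d\xi=\frac{m(1+\e A^2)\Pi}D\,dt,\qquad
 d\tau=\frac{d\rho}\rho+\frac{t+A-\e A(1-\e tA)}D\,dt .
$$
For symmetric $\psi$, the parenthesis in (\ref{stab}) equals
$$
 \frac{(\psi_\rho-A\psi_z)^2+(\e A\psi_\rho+\psi_z)^2}{\e(1+\e A^2)}.
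$$
This form is diagonal in $(\tau,\xi)$, and (\ref{stab}) becomes
$$
 \frac1{\xi_0}\int e^{m\tau}\psi(\tau,\xi_0)^2d\tau\le
 \iint e^{m\tau}(\psi_\xi^2+w\psi_\tau^2)\,d\xi\,d\tau,\qquad
 w:=(m\Pi)^{-2}.
$$
The weight $w$ is a decreasing function of $\xi$. Taking
$\psi=e^{-m\tau/2}h(\xi)$, cut off slowly in $\tau$, we get
\begin{equation}\label{oned}
 \frac{h(\xi_0)^2}{\xi_0}\le\int_0^{\xi_0}\Big(h'^2+\frac{m^2}4wh^2\Big)d\xi .
\end{equation}

By homogeneity of the operator, $U=e^\tau u(\xi)$ solves the linearized
equation. That is, $u''+(m+1)wu=0$, with $u>0$ on $[0,\xi_0)$ and
$u'(0)=u(\xi_0)=0$. So $m+1$ is the first eigenvalue of this problem,
and
$$
 (m+1)\int_0^{\xi_0}w\cos^2\frac{\pi\xi}{2\xi_0}\,d\xi\le\frac{\pi^2}{8\xi_0}.
$$
By Chebyshev's inequality for monotone functions, the mean value of
$\frac{m^2}4w$ is at most $\beta^2/\xi_0^2$, with $\beta$ as in
(\ref{criterion}). Insert $h=\cosh(\beta\xi/\xi_0)$ in (\ref{oned}) and
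use Chebyshev's inequality again. The result is $\beta\tanh\beta\ge1$.
But for $n\le5$ we have $\beta\le3\pi/8<6/5$ and $e^{2\beta}<11$, so
$\tanh\beta<5/6$. This is a contradiction.
\end{proof}

\section{Existence of a singular optimal configuration in three-dimensional
anisotropic media}\label{aniso}

In this last section $n=3$, the exponent $p>1$ is arbitrary, and
$k:=p-1$. The notation of sections \ref{cone}--\ref{six} is released.
Let $\|\cdot\|$ be the norm dual to
\begin{equation}\label{norm}
 N(S):=\sqrt{|S'|^2+\delta^2S_3^2}+\sqrt{\delta^2|S'|^2+S_3^2}.
\end{equation}
Its unit ball is the sum of two spheroids. Away from the origin $N^2$ is
real analytic with positive definite Hessian, and hence so is
$\|\cdot\|^2$. The convex conjugate of $\frac1p\|\cdot\|^p$ is
$G:=\frac1{p'}N^{p'}$.

As $\delta\to0$ the unit ball tends to a cylinder, and for that limit
norm $(|X'|-|X_3|)^+$ is calibrated by a divergence free field. We shall
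construct a nearby cone and absorb the error of the calibration by a
Hardy-type correction. Now $o(1)$ refers to $\delta\to0$, and constants
may depend on $p$ but not on $\delta$. We write $\rho=|X'|$, $z=X_3$,
$t=z/\rho$ and $\ell=(z^2+\rho^2/8)^{1/2}$. Fields are given by their
$(\rho,z)$ components in $\{z\ge0\}$ and are extended by reflection.

\begin{lemma}\label{cone3}
For small $\delta$ there are $t_0=1+o(1)$, a Lipschitz function
$\tilde U$ of degree one, and a divergence free field $S=(S_1,-S_2)$ of
degree zero, Lipschitz on the sphere, with the following properties.
Here $P:=\frac1{p'}-G(S)$.
\begin{enumerate}
\item[(i)] In $\Omega:=\{|t|<t_0\}$ we have $\tilde U>0$,
$\nabla\tilde U=DG(S)$, $S=(1-t,-t)+o(1)$, $S_2\ge ct$ and
$0\le P\le o(1)\tilde U/\ell$.
\item[(ii)] Outside $\Omega$ we have $\tilde U\le0$ and $S=(0,-1)+o(1)$.
Moreover
$$
 |N(S)-1|+|S\cdot\nabla\tilde U-1|\le o(1)\,T_0,\qquad
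 T_0:=\min\{-\tilde U/\ell,1\}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
For $\mu\in[0,1]$ let $\nu(\mu)=N(1-\mu,\mu)$. The partial derivatives of
$N$ at that point are $n_1=\nu-\mu\nu'$ and $n_2=\nu+(1-\mu)\nu'$, and
$$
 \nu''=\frac{\delta^2}{((1-\mu)^2+\delta^2\mu^2)^{3/2}}
 +\frac{\delta^2}{(\mu^2+\delta^2(1-\mu)^2)^{3/2}}.
$$
Put $b=\mu+t(1-\mu)$ and $a=n_1-tn_2=(1-t)\nu-b\nu'$. Let $\mu(t)$ and
$q(t)>0$ solve
\begin{equation}\label{ode3}
 \frac{d\mu}{dt}=\frac{(1-\mu)a\nu}{a^2+kb^2\nu\nu''},\qquad
 \frac{d\log q}{dt}=\frac{(1-\mu)b\nu\nu''}{a^2+kb^2\nu\nu''},\qquad
 \mu(0)=0 .
\end{equation}
While $a>0$, $\mu$ increases and stays below $1$, and $da/dt\le-n_2$.
Since $n_2$ is positive and increasing for $\mu>0$, $a$ has a first zero
$t_0$. Normalize $q(t_0)=1$, and for $t\le t_0$ set
$$
 \tilde U=\rho qa,\qquad S=\frac{q^k}\nu(1-\mu,-\mu).
$$
Equations (\ref{ode3}) give $d(qa)/dt=-qn_2$ and
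$d(tS_1+S_2)/dt=2S_1$. The first identity says that
$\nabla\tilde U=q(n_1,-n_2)=DG(S)$. The second says that $\dv S=0$.

Fix a small $\eta>0$. In the region $t\le1-\eta$,
$t/2\le\mu\le1-\eta/2$, we have $b\le3\mu$. There
$\nu\to1$, $n_1\to1$, $\mu(n_2-1)\to0$ and $\mu^2\nu''\to0$ uniformly.
Hence $d\mu/dt=(1-\mu)/(1-t)+o(1)$, which means that $(\mu-t)/(1-t)$ has
derivative $o(1)$. As $d\mu/dt=1$ at $t=0$, the solution stays in the
region and $\mu=t(1+o(1))$ on $[0,1-\eta]$. On this interval $\log q$
increases by
$$
 \int\frac ba\,\nu''d\mu\le C_\eta\int\mu\nu''d\mu
 =C_\eta\big(n_1(0)-n_1(\mu)\big)=o(1).
$$
On $[1-\eta,t_0]$ we have $\mu\ge1-2\eta$, so
$0\le d\log q/dt\le(1-\mu)/(kb)\le C\eta$. Also $n_2\to1$ uniformly for
$\mu\ge\frac14$, so $t_0=n_1/n_2\le1+o(1)$. Since $\eta$ is arbitrary,
$$
 t_0\to1,\qquad \mu=t+o(1),\qquad 0\le1-q\le o(1)(t_0-t).
$$
As $P=\frac1{p'}(1-q^p)$ and
$\tilde U=\rho\int_t^{t_0}qn_2\,dt\ge c\rho(t_0-t)$, (i) follows.

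For $t>t_0$, marking values at $t_0$ with a superscript, set
$$
 \tilde U=n_1^0\rho-n_2^0z,\qquad S_1=S_1^0\frac{t_0^2}{t^2},\qquad
 S_2=S_2^0+3t_0S_1^0\Big(1-\frac{t_0}t\Big).
$$
This continues $S$ as a continuous divergence free field. We have
$S_1^0=o(1)$ and $-\tilde U=n_2^0z(1-t_0/t)$, so
$|S-S^0|\le o(1)T_0$. Since $N(S^0)=S^0\cdot\nabla\tilde U=1$, (ii)
follows.
\end{proof}

\begin{theorem}\label{three}
Let $p>1$ and let $\delta>0$ be small, depending on $p$. For the norm
dual to (\ref{norm}), the function $U:=\tilde U^+$ is the only minimizer
of $\J$ in $\K(U)$. It is also the only solution of (\ref{design}) with
$\varphi=U$ and $\iota=|\Omega\cap B_1|$. Its free boundary is a double
cone in $\R^3$.
\end{theorem}
\begin{proof}
Let $0\le\zeta(t)\le1$ be smooth, equal to $1$ for $|t|\le\frac13$ and to
$0$ for $|t|\ge\frac12$. Put
$$
 W:=-S-\zeta\frac X\ell,\qquad d_1:=\ell\dv W=-2\zeta,\qquad
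 d_2:=W\cdot\nabla\ell=-S\cdot\nabla\ell-\zeta .
$$
Up to $o(1)$, the function $S\cdot\nabla\ell$ equals
$\frac\rho\ell(\frac{1-t}8-t^2)$ for $t\le1$ and $-z/\ell$ for $t\ge1$.
This is below $\frac12$ everywhere, and below $-c$ for $t\ge\frac13$.
Hence $d_1-d_2=S\cdot\nabla\ell-\zeta\le-2c_0$ for some $c_0>0$.

By Lemma \ref{cone3}(i), each of the two components of $W$ is bounded by
$C$ times the corresponding component of $S$, in absolute value. So the
square roots in $N(S+\lambda W)$ have first and second derivatives in
$\lambda$ bounded independently of $\delta$, for $|\lambda|\le c$.
Therefore
\begin{equation}\label{taylor}
 G(S+\lambda W)\le G(S)+\lambda W\cdot DG(S)+C\lambda^2,\qquad|\lambda|\le c .
\end{equation}

Let $v$ be a minimizer; it is bounded, by truncation. Define
$$
 s:=\frac{v-\tilde U}\ell\ge-C,\qquad T:=\min\{s,1\},\qquad
 Y_v:=\kappa\,\ell\,W\int_0^s\min\{u,1\}\,du,
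$$
where $\kappa>0$ is a small constant. Differentiating,
\begin{align}
 \dv Y_v&=\kappa TW\cdot\nabla(v-\tilde U)+\frac\kappa2T^2(d_1-d_2)
 +\kappa(s-1)^+d_1\label{divY}\\
 &\le\kappa TW\cdot\nabla(v-\tilde U)-c_0\kappa T^2 .\notag
\end{align}
We apply Young's inequality with the vector $S+\kappa TW$, and then
(\ref{taylor}) and (\ref{divY}). Fixing $\kappa$ small, independently of
$\delta$, we obtain on $\{v>0\}$
\begin{equation}\label{young}
 e(v)\ge S\cdot\nabla v+P+\dv Y_v
 +\kappa TW\cdot(\nabla\tilde U-DG(S))+\frac{c_0\kappa}2T^2 .
\end{equation}
We claim that, for small $\delta$, almost everywhere
\begin{equation}\label{calib}
 e(v)-e(U)\ge S\cdot\nabla(v-U)+\dv(Y_v-Y_U)
 +\frac{c_0\kappa}2T^2\,\one_{\Omega\cup\{v>0\}} .
\end{equation}

In $\Omega$ we have $Y_U=0$ and $e(U)=S\cdot\nabla U+P$. Where $v>0$,
(\ref{calib}) is then (\ref{young}). Where $v=0$, we use
$W\cdot\nabla U\le-q^p\le-\frac12$. By (\ref{divY}) and Lemma
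\ref{cone3}(i),
$$
 \dv Y_v+c_0\kappa T^2\le-\frac{\kappa U}{2\ell}\le-P,
$$
which again gives (\ref{calib}).

Outside $\Omega$ there is nothing to prove where $v=0$. Where $v>0$, we
have $W=-S$ and $0\le T\le1$. By Lemma \ref{cone3}(ii), the second and
fourth terms on the right of (\ref{young}) are $o(1)T_0$. On the other
hand, (\ref{divY}) applied to $U$, together with $|\nabla\ell|\le1$, gives
$$
 \dv Y_U=\kappa T_0\,S\cdot\nabla\tilde U
 +\frac\kappa2T_0^2\,S\cdot\nabla\ell\ge\kappa\Big(\frac12-o(1)\Big)T_0 .
$$
This proves (\ref{calib}).

The first two terms on the right of (\ref{calib}) integrate to zero. So
$\J(v)\le\J(U)$ forces $T=0$ on $\Omega\cup\{v>0\}$, that is, $v=U$.
Lemma \ref{volume} completes the proof.
\end{proof}

\end{document}
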